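\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Open Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Districting without a Radius Bound,\\ with Applications to Planar Steiner Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A balanced district is a connected vertex set in which every population group holds a prescribed share. Known approximation schemes for packing such districts into a planar graph require constant radius. We remove this requirement. On every graph that excludes a fixed minor, we obtain a $(1+\eps)$-approximation in quasi-polynomial time for districts of arbitrary radius, with the balance relaxed by a factor $1+\delta$. Without the relaxation, or on general graphs, it is NP-hard to achieve any finite ratio.

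We also study the problem behind the separation oracle for districting: find the cheapest district around a given center that meets a weight threshold. With no radius bound, this problem contains Steiner tree. We give a quasi-polynomial time approximation scheme (QPTAS) for it on planar digraphs. In particular, \emph{directed Steiner tree has a QPTAS on planar graphs}, where the best ratio known to us was logarithmic. We obtain the same for node-weighted Steiner tree and node-weighted $k$-MST on all minor-free graphs.
\end{abstract}

\section{Introduction}

In a districting problem, the vertices of a graph carry populations, and we select vertex-disjoint connected subgraphs, called districts, that cover as much population as possible. This formulation is due to Dharangutte, Gao, Huang and Yu~\cite{DGHY}. Chen, Chou, Dharangutte, Gao, Huang and Yu~\cite{CCD} developed its approximability on planar and related graphs. Two features of the model shape the known results.

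\paragraph{Composition} The population is divided into groups. A district is \emph{$c$-balanced} if each group makes up at least a $1/c$ fraction of it. A district may also be required to reach a \emph{threshold} $B$. Both properties are preserved when two disjoint districts are merged.

\paragraph{Radius} A district may be required to lie within distance $k$ of a center. The algorithms of~\cite{CCD} take $k$ to be a constant. In the original problem of~\cite{DGHY}, a district only has to be connected.

\subsection{Motivation}

The main application is a planar map whose vertices are precincts or census blocks. A district can contain thousands of them, so its radius is not small. Yet the exponent in the running time of the scheme in~\cite{CCD} grows with $k$, and the bound on their rounding loss is exponential in $k^2$. For districts that are merely connected, approximation schemes were known on complete graphs and trees~\cite{DGHY}. We ask whether one exists on planar graphs.

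The difficulty appears with a single district. Once the radius is unbounded, a district must decide which vertices to pass through in order to reach the population it needs. This is a Steiner tree problem with costs on the vertices. The same problem arises in the linear programming approach of~\cite{DGHY,CCD}, whose separation oracle looks for a cheap district under dual prices. If a district is the service area of a facility on a one-way network, it becomes directed Steiner tree. As far as we know, no approximation scheme was available for either Steiner problem on planar graphs, even in quasi-polynomial time.

\subsection{Related Work}

Chen et al.~\cite{CCD} give a constant approximation for constant strong radius on apex-minor-free graphs, and a PTAS when the composition requirement is slightly relaxed. The schemes of Dvo\v{r}\'ak and Lahiri~\cite{DL} also concern bounded distances. When the candidate subgraphs are \emph{listed explicitly}, planar packing has a QPTAS~\cite{AHW,PvLW}. Here there are exponentially many candidates.

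Undirected Steiner tree with \emph{edge} costs has a PTAS on planar graphs~\cite{BKM}. Cohen-Addad~\cite{Coh} gave a QPTAS for it and for $k$-MST on minor-free graphs; see also~\cite{CLPP}. With \emph{vertex} costs, Steiner tree has a constant approximation on minor-free graphs~\cite{DHK} and a $2.4$-approximation on planar graphs~\cite{BY}, and planar $k$-MST has a $(4+\eps)$-approximation~\cite{BLS}. Directed Steiner tree is hard to approximate within polylogarithmic factors in general~\cite{HK}. On planar digraphs, Friggstad and Mousavi~\cite{FM} obtained a ratio logarithmic in the number of terminals, using the separators of Thorup~\cite{Tho}. Chekuri et al.~\cite{CJK} extended their approach to more general problems.

We borrow several techniques. Buying the cheap part of a separator and enumerating the few remaining crossings goes back to planar TSP~\cite{GKP,AGKKW}, and \cite{Coh} is the work closest to our Section~\ref{sec:minor}. Our separator there combines the clique-minor argument of~\cite{AST,PRS} with the memoryless ball growing of~\cite{Bar}. Guessing a separator that depends on the optimum is the strategy of~\cite{AHW,PvLW}. Lemma~\ref{lem:spokes} is a variant of the Voronoi separators of Marx and Pilipczuk~\cite{MP}.

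\subsection{New Results}

Table~\ref{tab} compares our results with the best earlier bounds known to us.

\begin{table}[t]
\caption{Approximation guarantees. New results are in bold. All packing results in the table use $\delta$-relaxed districts.}\label{tab}
\centering\small
\begin{tabular}{l|l|l}
\toprule
Problem & Graph Type & Results\\
\midrule
Packing, constant radius & Apex-minor-free & PTAS \cite{CCD}\\
Packing, any radius & Minor-free & \textbf{QPTAS (Theorem~\ref{thm:pack})}\\
 & Minor-free & \textbf{additive PTAS (Theorem~\ref{thm:add})}\\
\midrule
Directed Steiner tree & Planar & $O(\log n)$ \cite{FM}\\
 & Planar & \textbf{QPTAS (Theorem~\ref{thm:dir})}\\
\midrule
Node-weighted Steiner tree, $k$-MST & Planar & $2.4$ \cite{BY}, \ $4+\eps$ \cite{BLS}\\
 & Minor-free & \textbf{QPTAS (Theorem~\ref{thm:undir})}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Packing districts of any radius} We give a QPTAS with relaxed composition on every minor-free class, for any fixed number of groups (Theorem~\ref{thm:pack}). The time becomes polynomial if the error is measured against the whole population (Theorem~\ref{thm:add}). Compactness can be imposed at any scale, at the price of a factor $O(1/\eps)$ in the weak radius (Corollary~\ref{cor:compact}). The objective in these results is the covered population, as in~\cite{DGHY}. We do not handle the independent objective weights allowed in~\cite{CCD}.

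\paragraph{The cheapest district} We give a deterministic QPTAS on planar digraphs that meets the threshold exactly (Theorem~\ref{thm:dir}). Hence planar directed Steiner tree is not APX-hard unless NP has quasi-polynomial time algorithms. For undirected graphs we cover all minor-free classes (Theorem~\ref{thm:undir}).

\paragraph{Hardness results} With exact balance, it is NP-hard to decide whether a planar graph has even one district of positive population. On general graphs this remains hard under a small constant relaxation (Theorem~\ref{thm:hard}).

\section{Preliminary}

\subsection{Problem Statement}

Let $G$ have vertex set $V$ with at most $n$ vertices, where $n\ge2$. For a function $g$ on $V$ we write $g(T)=\sum_{v\in T}g(v)$. Running times omit a factor polynomial in the bit length of the input. We take $\eps,\delta\in[1/n,1]$, since for smaller values we can try all vertex sets within the stated time bounds.

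\paragraph{Packing districts.} Fix an integer $d\ge2$ and a rational $c\ge2$. We are given group weights $w_1,\dots,w_d:V\to\mathbb Z_{\ge0}$ and a threshold $B\ge0$. The \emph{population} is $w=w_1+\dots+w_d$. A \emph{district} is a nonempty set $T$ with $G[T]$ connected. It is \emph{$\delta$-relaxed} if
\[
w_i(T)\ge\frac{w(T)}{c(1+\delta)}\quad\text{for all }i,\qquad\text{and}\qquad w_1(T)\ge(1-\delta)B .
\]
It is \emph{valid} if these inequalities hold with $\delta=0$. Let $\OPT$ be the largest population covered by disjoint valid districts. The $c$-balanced districting problem is the case $d=2$, $B=0$.

\paragraph{The cheapest district.} We are given a digraph $G$, a center $\gamma$, costs $y:V\to\mathbb Z_{\ge0}$, profits $\pi:V\to\mathbb Z_{\ge0}$ and a threshold $B$. We seek a set $X\ni\gamma$ of minimum cost such that $\pi(X)\ge B$ and every vertex of $X$ is reachable from $\gamma$ in $G[X]$. In the undirected version, edges can be used in both directions.

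Steiner tree is the case where $\pi$ indicates the terminals and $B$ is their number. The $k$-MST problem is the case $\pi\equiv1$, $B=k$, minimized over $\gamma$. Costs on arcs are modeled by subdividing the arcs, which preserves planarity.

\subsection{Algorithmic Framework}

Both algorithms recursively split a \emph{piece} $C\subseteq V$ into pieces of at most half its size. Some vertices of each separator are discarded. The others join the solution and are grouped into a few connected sets, called \emph{anchors}. A piece interacts with the rest of the solution only through the anchors. Throughout, we put
\[
L=\lfloor\log_2n\rfloor+1\qquad\text{and}\qquad\Lambda=\lceil\ln(4n)\rceil .
\]
Thus $n<2^L$, and the recursion has at most $L$ levels. Both algorithms work with small positive costs.

\begin{lemma}\label{lem:round}
Let $\eta\in(0,1]$. For the cheapest district problem on a class closed under vertex deletion, a $(1+\eta)$-approximation for costs in $\{1,\dots,\lfloor n/\eta\rfloor+1\}$ gives a $(1+\eta)^2$-approximation for arbitrary costs, using at most $n$ calls.
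\end{lemma}
\begin{proof}
Let $S$ be optimal. Guess the largest cost $M$ of a vertex in $S$, and delete all costlier vertices. If $M=0$, return everything reachable from $\gamma$. Otherwise put $\mu=\eta M/n$ and $y'(v)=\lfloor y(v)/\mu\rfloor+1$. A $(1+\eta)$-approximate solution $X$ for $y'$ satisfies
$y(X)\le\mu y'(X)\le(1+\eta)\mu y'(S)\le(1+\eta)(y(S)+\mu n)\le(1+\eta)^2y(S)$.
\end{proof}

\section{Technical Overview}

Fix an unknown solution $S$. In each piece we want a separator whose intersection with $S$ can be described briefly, after $S$ has been enlarged by an $\eta/L$ fraction of its cost in that piece. The total enlargement is then an $\eta$ fraction.

\subsection{Shells and Cheap Trees (Section~\ref{sec:minor})}

The boundary of a ball with random radius of order $\rho$ contains a vertex $v$ with probability at most $y(v)/\rho$. The degree of $v$ does not enter this bound, which is why vertex costs are harmless. If $\rho$ is a $1/\mathrm{polylog}(n)$ fraction of $y(S)$, then such boundaries contain only $\mathrm{polylog}(n)$ vertices of $S$, and we can guess them. When no small ball can be cut off, the large component has small diameter. We then buy a cheap tree in it. Since a clique minor is excluded, we never need to keep $h$ such trees at once.

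For packing, the cost of a vertex is its population. The trees we buy may run through many districts and merge them. Merging preserves validity, and the little population that is added can spoil only a small part of the solution.

\subsection{Carving in the Order of the Solution (Section~\ref{sec:dir})}

In a digraph, the solution leaves a random out-ball only a few times, but it may enter the ball arbitrarily often. We therefore cannot guess the crossings. Instead we cover the solution by $s$ out-balls, each of radius about $y(S)/s$ up to a logarithmic factor. Planarity gives a separator made of $O(\sqrt s)$ paths that start at the centers of the balls. These paths are cheap, and we buy them.

The remaining obstacle is circularity. We would like to treat every bought vertex as being served from the center of its path. But the route by which the solution reaches that center may cross the same path, or another bought path, many times. Our main idea for digraphs is to grow the balls in the order in which the solution reaches their centers. The route to each center then lies entirely in earlier balls, so no circular dependence can arise.

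\section{$(1+\eps)$-approximation on Minor-Free Graphs}\label{sec:minor}

In this section $G$ is undirected and has no $K_h$ minor. In the next four statements $h$, $d$ and $c$ are fixed.

\begin{theorem}\label{thm:pack}
A randomized algorithm with running time $n^{O(\log^3n/(\eps\delta))}$ returns disjoint $\delta$-relaxed districts. With probability at least $1-1/n$, they cover a population of at least $\OPT/(1+\eps)$.
\end{theorem}

\begin{theorem}\label{thm:add}
A deterministic algorithm with running time $n^{O(1/(\eps\delta))}$ returns disjoint $\delta$-relaxed districts that cover a population of at least $\OPT-\eps w(V)$.
\end{theorem}

\begin{corollary}\label{cor:compact}
Give the edges nonnegative lengths, and let $k>0$ be arbitrary. Let $\OPT_k$ be the optimum over valid districts that are each contained in a ball of radius $k$ in $G$. Theorem~\ref{thm:pack} holds with $\OPT_k$ in place of $\OPT$, and with any two vertices of an output district at distance $O(k/\eps)$ in $G$.
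\end{corollary}

\begin{theorem}\label{thm:undir}
For polynomially bounded profits, the undirected cheapest district problem has a randomized $(1+\eps)$-approximation with running time $n^{O(\log^3n/\eps)}$.
\end{theorem}

We derive these from a statement about sums over components. Let each vertex have a cost $y(v)\in\{1,\dots,W\}$ and a vector $a(v)\in\{0,\dots,W\}^b$, where $b$ is fixed. For a polynomial-time computable function $f$, define the \emph{score} of $X\subseteq V$ as
\[
F(X)=\sum_{K\text{ component of }G[X]}f(a(K)).
\]

\begin{lemma}\label{lem:main}
Given $\eta\in(0,1]$, a randomized algorithm with running time $(nW)^{O(h^2\log^3n/\eta)}$ returns a set $X$ with the following guarantee. For each fixed $S\subseteq V$, with probability at least $1-1/n$ there is a set $Y$ with $y(Y)\le\eta\,y(S)$ and $F(X)\ge F(S\cup Y)$.
\end{lemma}

\subsection{A Random Separator}

\begin{lemma}\label{lem:sep}
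Let $C\subseteq V$ be nonempty and let $\rho\ge1$ be a power of two. A randomized procedure, running in time polynomial in $n$ and $\rho$, either fails or returns disjoint sets $Z,Y_1,\dots,Y_t\subseteq C$ with $t<h$, such that:
\begin{enumerate}
\item each $G[Y_i]$ is connected and $y(Y_i)\le2h\Lambda\rho$;
\item each component of $G[C\setminus(Z\cup Y_1\cup\dots\cup Y_t)]$ has at most $|C|/2$ vertices.
\end{enumerate}
It fails with probability at most $1/4$. It returns a set $Z$ containing a given vertex $v$ with probability at most $y(v)/\rho$.
\end{lemma}

\begin{proof}
We maintain a set $Z$ and a list of disjoint, connected, pairwise adjacent sets $Y_i$. Both are initially empty. The list is a model of a clique minor, so it always has fewer than $h$ members.

At the start of a round, consider $G[C\setminus(Z\cup\bigcup_iY_i)]$. If no component has more than $|C|/2$ vertices, return $Z$ and the list. Otherwise let $K$ be the unique such component, and drop from the list every set that has no neighbor in $K$. The set $K$ is still a component afterwards.

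For $u,v\in K$, let $\operatorname{dist}(u,v)$ be the least cost of a $u$--$v$ path in $G[K]$, counting both ends. Define
\[
\mathrm{Ball}(u,R)=\{v:\operatorname{dist}(u,v)\le R\},\qquad
\mathrm{Shell}(u,R)=\{v:\operatorname{dist}(u,v)-y(v)\le R<\operatorname{dist}(u,v)\}.
\]
For $R\ge0$, the union of these two sets contains $u$ and every neighbor in $K$ of the ball.

\emph{Case 1: some $u\in K$ has $|\mathrm{Ball}(u,\Lambda\rho)|\le|C|/2$.} Draw an integer $R\ge0$ with $\Pr[R\ge j]=(1-1/\rho)^j$. Fail if $R>\Lambda\rho$. Otherwise add $\mathrm{Shell}(u,R)$ to $Z$. This cuts the ball off, and the ball has at most $|C|/2$ vertices. So the large component of the next round, if there is one, avoids both the ball and the shell.

\emph{Case 2: all these balls have more than $|C|/2$ vertices.} Any two of them intersect, so any two vertices of $K$ are joined in $G[K]$ by a path of cost at most $2\Lambda\rho$. Fix $u\in K$. For each listed set, take such a path from $u$ to a neighbor of that set. Append to the list the union of $\{u\}$ and these paths. It is connected, is adjacent to every listed set, and costs at most $2h\Lambda\rho$.

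In both cases only vertices of $K$ are removed, so the next large component is a subset of $K\setminus\{u\}$. There are thus at most $n$ rounds that reach one of the two cases, and each fails with probability at most $e^{-\Lambda}\le1/(4n)$.

Fix a vertex $v$. Say that a round of Case~1 \emph{reaches} $v$ if $v\in K$ and $R\ge\operatorname{dist}(u,v)-y(v)$. Condition on the past and on the current round reaching $v$. By memorylessness, $v$ lies in the shell with probability $1-(1-1/\rho)^{y(v)}\le y(v)/\rho$. A vertex that has been reached is in no later $K$, so at most one round reaches $v$. Summing over the rounds gives $\Pr[v\in Z]\le y(v)/\rho$.
\end{proof}

\subsection{The Search Space}

Put $p=\lceil16h^2\Lambda L/\eta\rceil$ and $\tau=\lceil\log_2(n^2L)\rceil$. For a piece $C$ and each power of two $\rho\le nW$, run Lemma~\ref{lem:sep} independently $\tau$ times. Each successful run is a \emph{cut} of $C$, and the components in item~2 are its \emph{children}. We start from $C=V$ and treat all children recursively, with fresh randomness.

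The family $\cF(C)$ consists of all subsets of $C$ of size at most $p$, together with all sets
\begin{equation}\label{eq:family}
P\cup Y_1\cup\dots\cup Y_t\cup\bigcup_{C'}X_{C'} .
\end{equation}
Here $(Z,Y_1,\dots,Y_t)$ is a cut of $C$, $P\subseteq Z$ has at most $p$ vertices, and $X_{C'}\in\cF(C')$ for each child $C'$ of the cut.

\begin{lemma}\label{lem:space}
For each $S\subseteq V$, with probability at least $1-1/n$ some $X\in\cF(V)$ satisfies $X\supseteq S$ and $y(X\setminus S)\le\eta\,y(S)$.
\end{lemma}

\begin{proof}
We prove the following by induction on $\ell$. If $C$ is a piece with $|C|<2^\ell$, then with probability at least $1-\ell|C|2^{-\tau}$ some $X\in\cF(C)$ satisfies
\[
X\supseteq S\cap C\qquad\text{and}\qquad y(X\setminus S)\le(\ell\eta/L)\,y(S\cap C).
\]
The case $\ell=0$ is vacuous, and $\ell=L$ gives the lemma.

Let $s=y(S\cap C)$. If $s\le p$, then $|S\cap C|\le p$ and we take $X=S\cap C$. Otherwise let $\rho$ be the largest power of two that is at most $\eta s/(2h^2\Lambda L)$. We have $1\le\rho\le nW$. For a run with this $\rho$,
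\[
\mathbf E|Z\cap S|\le s/\rho\le4h^2\Lambda L/\eta\le p/4 .
\]
By Markov's inequality, the run succeeds and has $|Z\cap S|\le p$ with probability at least $1/2$. So one of the $\tau$ runs does so, except with probability $2^{-\tau}$. Take the first such cut. Use $P=Z\cap S$ in~\eqref{eq:family}, and obtain the sets $X_{C'}$ by induction.

The sets $Y_i$ cost at most $2h^2\Lambda\rho\le\eta s/L$ in total. The children are disjoint, so they contribute at most $(\ell-1)\eta s/L$ to $y(X\setminus S)$. The failure probability is at most $2^{-\tau}+(\ell-1)|C|2^{-\tau}\le\ell|C|2^{-\tau}$.
\end{proof}

Optimizing over this family is a dynamic program, which we give in Appendix~\ref{app}.

\begin{lemma}\label{lem:dp}
A set of maximum score in $\cF(V)$ can be found in time $(nW)^{O(Lp)}$. On a graph of treewidth at most $t\ge1$, a set of maximum score among all vertex sets can be found in time $(nW)^{O(t)}$.
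\end{lemma}

Since $Lp=O(h^2\log^3n/\eta)$, Lemmas~\ref{lem:space} and~\ref{lem:dp} prove Lemma~\ref{lem:main}.

\subsection{A Score for Districts}

Given a unit $\mu>0$, put $a_i(v)=\lfloor w_i(v)/\mu\rfloor$ and $y(v)=\lfloor w(v)/\mu\rfloor+1$, and let $a(v)=(a_1(v),\dots,a_d(v),y(v))$. Call a connected set $K$ \emph{certified} if
\[
a_i(K)\ge\frac{y(K)}{c(1+\delta)}\quad\text{for all }i,\qquad\text{and}\qquad\mu a_1(K)\ge(1-\delta)B .
\]
Let $f(a(K))=\mu\sum_ia_i(K)$ if $K$ is certified, and $0$ otherwise. We have $\mu a_i\le w_i$ and $\mu y\ge w$. Hence the certified components of any $G[X]$ are disjoint $\delta$-relaxed districts, and their total population is at least $F(X)$.

\begin{lemma}\label{lem:stable}
Let $S$ be a union of disjoint valid districts. For every $Y\subseteq V$,
\[
F(S\cup Y)\ge w(S)-\frac{3c}{\delta}\bigl(w(Y)+d\mu n\bigr).
\]
\end{lemma}

\begin{proof}
For a component $K$ of $G[S\cup Y]$, put $e(K)=w(K\setminus S)+d\mu|K|>0$. It suffices to show that $K$ scores at least $w(K\cap S)-(3c/\delta)e(K)$. This is clear if the bound is negative, so assume $e(K)\le\delta\,w(K\cap S)/(3c)$.

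Each district of $S$ lies in one component, so $K\cap S$ is a nonempty disjoint union of valid districts. Thus $w_i(K\cap S)\ge w(K\cap S)/c$ for all $i$, and $w_1(K\cap S)\ge B$. It follows that
\begin{align*}
\mu a_i(K)&\ge w_i(K\cap S)-e(K)\ge(1-\delta/3)\,w_i(K\cap S),\\
\mu y(K)&\le w(K\cap S)+e(K)\le(1+\delta/3)\,w(K\cap S).
\end{align*}
Since $(1-\delta/3)(1+\delta)\ge1+\delta/3$ for $\delta\le1$, the set $K$ is certified. Its score is at least $w(K)-d\mu|K|\ge w(K\cap S)-e(K)$.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
Let $S$ be the union of an optimal packing, and assume $\OPT>0$. Guess the largest population $M$ of a vertex in $S$, and delete all heavier vertices. Put $\eta=\eps\delta/(18c)$ and $\mu=\eta M/(dn)$. Then we may take $W=O(n/\eta)$, and $d\mu n\le\eta\OPT$.

Apply Lemma~\ref{lem:main}. The set $Y$ in its guarantee satisfies
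\[
w(Y)\le\mu y(Y)\le\eta\mu y(S)\le\eta(\OPT+\mu n)\le2\eta\OPT .
\]
By Lemma~\ref{lem:stable}, $F(X)\ge(1-9c\eta/\delta)\OPT=(1-\eps/2)\OPT\ge\OPT/(1+\eps)$. Return the certified components for the best guess of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
We use the following theorem of Bandyapadhyay et al.~\cite{BLL}. For fixed $h$ and any $r\ge1$, the vertices of a $K_h$-minor-free graph can be partitioned in polynomial time into sets $Z_1,\dots,Z_r$ such that, for each $j$, contracting the components of $G[Z_j]$ gives a graph of treewidth $O(r)$.

Assume $w(V)>0$. Take $r=\lceil6c/(\eps\delta)\rceil$, let $Z_j$ be the part of least population, and put $\mu=w(V)/(rdn)$. Contract the components of $G[Z_j]$, adding up their vectors, and maximize the score by Lemma~\ref{lem:dp}. If $S$ is the union of an optimal packing, then $S\cup Z_j$ is one of the candidates. By Lemma~\ref{lem:stable}, its score is at least $\OPT-(3c/\delta)\cdot2w(V)/r\ge\OPT-\eps w(V)$.
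\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
There is a constant $\beta=\beta(h)$ with the following property~\cite{KPR,FT}. For any $\Delta>0$, one can sample in polynomial time a partition of $V$ into parts of diameter at most $\Delta$ in $G$, such that each ball of radius $k$ is split with probability at most $\beta k/\Delta$.

Take $\Delta=8\beta k/\eps$ and delete the edges between different parts. By Markov's inequality, with probability at least $1/2$ the surviving districts of an optimal packing cover at least $(1-\eps/4)\OPT_k$. Apply Theorem~\ref{thm:pack} with accuracy $\eps/4$, and note that $(1-\eps/4)/(1+\eps/4)\ge1/(1+\eps)$. Keep the best of $O(\log n)$ repetitions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undir}]
Put $\eta=\eps/3$. By Lemma~\ref{lem:round}, assume that the costs lie in $\{1,\dots,W\}$, where $W$ is polynomial in $n$ and also bounds the profits. Let $a(v)$ consist of $y(v)$, $\pi(v)$ and the indicator of $v=\gamma$. A component $K$ scores $nW+1-y(K)$ if it contains $\gamma$ and has $\pi(K)\ge B$. Otherwise it scores $0$.

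If $S$ is optimal and $y(Y)\le\eta y(S)$, then $F(S\cup Y)\ge nW+1-(1+\eta)y(S)$ and $F(S\cup Y)>0$. So in the set returned by Lemma~\ref{lem:main}, the component of $\gamma$ is a solution of cost at most $(1+\eta)y(S)$.
\end{proof}

\section{$(1+\eps)$-approximation on Planar Digraphs}\label{sec:dir}

\begin{theorem}\label{thm:dir}
The cheapest district problem on planar digraphs has a deterministic $(1+\eps)$-approximation with running time $n^{O(\log^5n/\eps^2)}$. In particular, this holds for directed Steiner tree on planar digraphs, with costs on arcs or vertices.
\end{theorem}

Put $\eta=\eps/3$. By Lemma~\ref{lem:round}, we assume that the costs lie in $\{1,\dots,W\}$ with $W=O(n/\eta)$. Components and planarity refer to the underlying undirected graph. We prove the theorem at the end of the section.

\subsection{Separators Made of Root Paths}

There is an absolute integer constant $\kappa\ge1$ such that every planar graph with a dominating set of size $s\ge1$ has treewidth at most $\kappa\sqrt s-1$~\cite{ABF}. Consequently, for any nonnegative vertex weights, one can delete at most $\kappa\sqrt s$ of its vertices so that each remaining component has at most half of the total weight.

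In a rooted forest, the \emph{root path} of a vertex is the path to it from the root of its tree.

\begin{lemma}\label{lem:spokes}
Let $H$ be a planar graph with nonnegative vertex weights and with a spanning forest of $s$ rooted trees. There are at most $\kappa\sqrt s$ root paths whose deletion leaves only components with at most half of the total weight.
\end{lemma}

\begin{proof}
Embed $H$ in the plane and thicken each tree into a thin disk. Walking around the disk visits the vertices of the tree in the order of an Euler tour. Call each visit a \emph{corner} of the visited vertex; a one-vertex tree has one corner. Each non-forest edge leaves each of its ends at a specific corner.

Build a graph $H'$ on the corners and one new \emph{hub} for each tree. Join consecutive corners of each tour. Join each hub to all corners of its tree, drawing these edges inside the disk. For each non-forest edge, join its two corners. The graph $H'$ is planar, and the $s$ hubs dominate it. Put the weight of each vertex of $H$ on one of its corners. There is a set $A$ of at most $\kappa\sqrt s$ vertices such that each component of $H'-A$ has at most half of the weight.

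Delete from $H$ the root path of every vertex that has a corner in $A$. Let $v$ be a surviving vertex. Neither $v$ nor any of its descendants has a corner in $A$. The corners of $v$ and its descendants are consecutive in the tour, so all corners of $v$ lie in one component of $H'-A$. If two surviving vertices are adjacent in $H$, then they have adjacent corners, so they determine the same component. Thus each remaining component of $H$ weighs no more than some component of $H'-A$.
\end{proof}

\subsection{States and Splits}

Put $q=\lceil2\kappa\Lambda L/\eta\rceil$. Since $\Lambda\ge2$, we have $q\ge4\kappa L$, and therefore
\begin{equation}\label{eq:q}
1+2\kappa qL\le q^2 .
\end{equation}

\paragraph{States.} An \emph{anchor} is now a set $Q$ with a designated \emph{root} from which all of $Q$ is reachable in $G[Q]$. A \emph{state} consists of a piece $C$ and an ordered list of anchors $Q_1,\dots,Q_m$, all pairwise disjoint. Some of the anchors are marked as \emph{demands}.

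For $X\subseteq C$, an \emph{$X$-path} is a directed path with at least one arc that starts in an anchor and has all its internal vertices in $X$. The set $X$ is \emph{feasible} if:
\begin{itemize}
\item[(F1)] each vertex of $X$ is the end of an $X$-path;
\item[(F2)] the root of each demand $Q_j$ is the end of an $X$-path that starts in some $Q_i$ with $i<j$.
\end{itemize}
The initial state has $C=V\setminus\{\gamma\}$, the single anchor $\{\gamma\}$, and no demands. A set $X$ is feasible for it exactly when all of $X$ is reachable from $\gamma$ in $G[X\cup\{\gamma\}]$.

\paragraph{Carvings.} A \emph{carving} is a sequence of steps. Each step has a radius $R\in\{0,\dots,nW\}$ and a \emph{source}, which is either an anchor or an uncarved vertex of $C$. The anchors occur as sources once each, in their given order.

In a step, distances from the source are measured along directed paths whose vertices after the first are uncarved vertices of $C$. The cost of the first vertex is not counted. The \emph{cell} of the step consists of the source and all vertices at distance at most $R$ from it. The vertices of the cell that lie in $C$ become carved. Using a fixed rule, choose a shortest-path tree of the cell, treating the source as a single node. The tree path from the source to a carved vertex is a \emph{spoke}. Apart from its first vertex, a spoke costs at most $R$.

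\paragraph{Splits.} A \emph{split} of a state is specified as follows.
\begin{enumerate}
\item Choose a carving with at most $4q^2$ steps, and choose at most $2\kappa q$ spokes. Let $U\subseteq C$ be the set of carved vertices. Let $Y\subseteq U$ be the set of vertices of $C$ on chosen spokes.
\item The \emph{children} are the components of $G[U\setminus Y]$. Each must have at most $|C|/2$ vertices.
\item Form a \emph{new list} of anchors, ordered by step. A step with source $Q_i$ contributes the anchor $Q_i^+$, which is $Q_i$ together with the chosen spokes of its cell, and has the same root as $Q_i$. A step whose source is a vertex contributes an anchor only if its cell has a chosen spoke. That anchor is the union of the chosen spokes of the cell, rooted at the source, and we call it \emph{fresh}.
\item Call an anchor of the new list \emph{pending} if it is fresh, or if it is $Q_j^+$ for a demand $Q_j$. Each pending anchor must either have an arc into its root from an earlier anchor of the new list, or be assigned to one child.
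\end{enumerate}
The state of a child $C'$ consists of $C'$ and the new list. Its demands are the anchors assigned to $C'$. The new list has at most $m+2\kappa q$ members.

\begin{lemma}\label{lem:sound}
Fix a split. If $X_{C'}$ is feasible for the state of each child $C'$, then $X=Y\cup\bigcup_{C'}X_{C'}$ is feasible for the original state.
\end{lemma}

\begin{proof}
Here $X$-paths refer to the original state. Define the \emph{rank} of an anchor $Q$ of the new list as the largest $i$ such that $Q_i^+$ equals or precedes $Q$, and as $0$ if there is none. By item~4 and (F2) for the children, the root of each pending anchor is the end of a path that starts in an earlier anchor of the new list and has its internal vertices in $X$.

We claim that if $Q$ has rank $i$, then each vertex of $Q\cap C$ is the end of an $X$-path starting in $Q_1\cup\dots\cup Q_i$. We use induction along the new list. If $Q=Q_i^+$, follow a spoke from $Q_i$. If $Q$ is fresh, its root is reached from a vertex $x$ of an earlier anchor, whose rank is at most $i$. Either $x\in Q_1\cup\dots\cup Q_i$, or the induction hypothesis applies to $x$. Concatenating and then following a spoke gives a walk, which contains the required path.

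The claim gives (F1) for the vertices of $Y$. A vertex of $X_{C'}$ is reached through $X_{C'}$ from an anchor of the new list, so the claim gives (F1) for it as well. Finally, let $Q_j$ be a demand. Then $Q_j^+$ is pending, so its root is reached from an anchor of rank less than $j$. The claim gives (F2).
\end{proof}

\subsection{Existence of a Cheap Split}

\begin{lemma}\label{lem:complete}
Let $S\neq\emptyset$ be feasible for a state with $m\le q^2$ anchors. There is a split such that $S\subseteq U$, $y(Y\setminus S)\le\eta\,y(S)/L$, and $S\cap C'$ is feasible for the state of each child $C'$.
\end{lemma}

\begin{proof}
The \emph{level} of $x\in S$ is the least $i$ such that some $S$-path from $Q_i$ ends at $x$. Choose such a path with the fewest arcs, and call the predecessor of $x$ on it the \emph{parent} of $x$. A parent in $S$ also has level $i$, since a smaller level would pass on to $x$. It is also reached from $Q_i$ with fewer arcs. So following parents from $x$ leads through vertices of level $i$ to a vertex of $Q_i$. We call the vertices met on the way, including the last one, the \emph{ancestors} of $x$.

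\paragraph{Choosing the carving.} Put $\rho=y(S)/q^2$. Draw the radii independently from the exponential distribution with mean $\rho$. Rounding a radius down, and capping it at $nW$, does not change the cell. For $i=1,\dots,m$, do the following:
\begin{itemize}
\item perform the step with source $Q_i$;
\item while some vertex of level $i$ is uncarved, choose one whose ancestors in $S$ are all carved, and perform a step with it as the source.
\end{itemize}
At the end $S\subseteq U$. The order of the steps has two consequences:
\begin{itemize}
\item[(O1)] if $x\in S$ is a source, then all ancestors of $x$ lie in the cells of earlier steps;
\item[(O2)] all vertices of level less than $j$ lie in the cells of steps before the step of $Q_j$.
\end{itemize}

We next bound the number of steps. Let $x\in S$ have parent $x'$. By (O1), $x$ can become a source only if it is still uncarved after the step in which $x'$ joins a cell. Consider a step before which neither $x$ nor $x'$ is in a cell, and condition on the past. Let $\Delta$ be the distance from the source to $x'$. Here $\Delta=0$ if $x'$ belongs to the source, and $\Delta=\infty$ if $x'$ is unreachable or lies in another anchor.

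The vertex $x'$ joins the cell exactly when $R\ge\Delta$, and $x$ joins it as well if $R\ge\Delta+y(x)$. For finite $\Delta$, memorylessness gives
\[
\Pr[R<\Delta+y(x)\mid R\ge\Delta]=1-e^{-y(x)/\rho}\le y(x)/\rho .
\]
Since $x'$ joins only one cell, summing over the steps shows that $x$ becomes a source with probability at most $y(x)/\rho$. The expected number of vertex sources is therefore at most $q^2$, and their number exceeds $3q^2$ with probability at most $1/3$.

There are at most $n$ steps, so some radius exceeds $\Lambda\rho$ with probability at most $ne^{-\Lambda}\le1/4$. We may thus fix an outcome with at most $m+3q^2\le4q^2$ steps, all of radius at most $\Lambda\rho$.

\paragraph{Choosing the spokes.} In $G[U\cup Q_1\cup\dots\cup Q_m]$, contract each anchor to a vertex. The anchors are connected, so the result is planar. The trees of the cells form a spanning forest with at most $4q^2$ trees. Give weight $1$ to the vertices of $U$ and weight $0$ to the contracted anchors. Lemma~\ref{lem:spokes} gives at most $2\kappa q$ root paths. Choose as spokes those that end in $U$. Every component of $G[U\setminus Y]$ then has at most $|U|/2\le|C|/2$ vertices. All vertex sources belong to $S$, so
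\[
y(Y\setminus S)\le2\kappa q\cdot\Lambda\rho=\frac{2\kappa\Lambda}{q}\,y(S)\le\frac{\eta}{L}\,y(S).
\]

\paragraph{Feasibility of the children.} For $x\in S$, follow its ancestors until the first one that lies in an anchor of the new list. Reversed, this is a directed path $P_x$ from that anchor to $x$. Its internal vertices lie in $S\setminus Y$ and are consecutive on a path, so they all lie in one child. If $x$ belongs to a child $C'$, they lie in $C'$. This proves (F1) for $S\cap C'$.

For each pending anchor we now find a path to its root that starts in an earlier anchor of the new list and has its internal vertices in $S\setminus Y$. Recall that each anchor of the new list is contained in the cell of its own step.
\begin{itemize}
\item For a fresh anchor with root $x$, take $P_x$. By (O1), it starts in an earlier anchor.
\item For $Q_j^+$, where $Q_j$ is a demand, (F2) for $S$ gives an arc into its root from a vertex $x$. This vertex lies in some $Q_i$ with $i<j$, or lies in $S$ and has level less than $j$. If $x$ is in an anchor of the new list, take this arc. Otherwise take $P_x$ followed by this arc. By (O2), the path starts in an anchor earlier than $Q_j^+$.
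\end{itemize}
If the path is a single arc, item~4 is satisfied directly. Otherwise its internal vertices lie in one child, and we assign the anchor to that child. This completes the split and proves (F2) for every child.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dir}}

For a state, we recursively compute a table of feasible sets. It holds at most one set for each cost in $\{0,\dots,nW\}$, namely the most profitable candidate of that cost. The candidates are:
\begin{itemize}
\item the empty set, if it is feasible;
\item for each split, the unions of $Y$ with one table entry from each child.
\end{itemize}
They are feasible by Lemma~\ref{lem:sound}. Costs and profits add up over the children, so the best candidates can be found by processing one child at a time, as in the knapsack dynamic program.

We prove the following by induction on $\ell\le L$. Let a state have $|C|<2^\ell$ and $m\le1+2\kappa q(L-\ell)$, and let $S$ be feasible for it. Then its table contains a set $X$ with
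\[
\pi(X)\ge\pi(S)\qquad\text{and}\qquad y(X)\le(1+\ell\eta/L)\,y(S).
\]
This is clear if $S=\emptyset$, which covers $\ell=0$. Otherwise, \eqref{eq:q} allows us to apply Lemma~\ref{lem:complete}. The children of the resulting split satisfy the hypothesis for $\ell-1$, with the feasible sets $S\cap C'$. Since $S\subseteq U$, the sets $S\cap Y$ and $S\cap C'$ partition $S$. The union of $Y$ and the entries given by induction therefore has profit at least $\pi(S)$. Its cost is at most
\[
y(Y\setminus S)+y(Y\cap S)+\Bigl(1+\frac{(\ell-1)\eta}{L}\Bigr)\sum_{C'}y(S\cap C')\le\Bigl(1+\frac{\ell\eta}{L}\Bigr)y(S).
\]

Now take the initial state, with $\ell=L$. Return the cheapest entry $X$ with $\pi(X)+\pi(\gamma)\ge B$, together with $\gamma$. This is a $(1+\eta)$-approximation for the rounded costs, and $(1+\eta)^2\le1+\eps$.

A split is described by $O(q^2)$ vertices, radii and assignments. A state therefore has $(nW)^{O(q^2)}$ splits, each with at most $n$ children. The recursion has at most $L$ levels, so the running time is $(nW)^{O(q^2L)}=n^{O(\log^5n/\eps^2)}$. \qed

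\section{Hardness Results}

The following theorem shows that Theorem~\ref{thm:pack} needs both the relaxation and a restriction on the graph.

\begin{theorem}\label{thm:hard}
Let $d=2$ and $B=0$, and fix $c\ge2$. The following hold even for polynomially bounded weights.
\begin{enumerate}
\item It is NP-hard to decide whether a planar graph has a valid district of positive population.
\item There is a constant $\delta_0>0$ such that it is NP-hard to distinguish graphs that have a valid district of positive population from graphs that have no $\delta_0$-relaxed district of positive population.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $J$ be a graph with $N$ vertices and $m\ge2$ edges, let $k\le\min(N,m)$, and let $0<\beta\le1/(4c)$. Subdivide every edge of $J$. Give the original vertices the weights $(w_1,w_2)=(0,\beta)$, and give the subdividing vertices the weights $(1,0)$. Add a vertex $z$ with weights $(0,(c-1)m-\beta k)$, whose neighbors are specified below. At the end, scale all weights to integers.

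Consider a district $T$ with $j$ original vertices and $e$ subdividing vertices. Suppose first that $z\notin T$. If $e=0$, then $w_1(T)=0$. If $e\ge1$, then $j\le2e$, and so $w_2(T)<w(T)/(2c)$. In neither case is $T$ a $\delta$-relaxed district for any $\delta\le1$. If $z\in T$, then
\[
\sigma(T):=c\,w_1(T)-w(T)=-(c-1)(m-e)-\beta(j-k).
\]
Validity requires $\sigma(T)\ge0$. Conversely, $T$ is valid if $e=m$ and $j=k$.

For item~1, we reduce from connected vertex cover in connected planar graphs, which is NP-hard~\cite{GJ}. Join $z$ to a single subdividing vertex, and put $\beta=1/(4cN)$. Then $\sigma(T)\ge0$ forces $e=m$ and $j\le k$, so the original vertices of $T$ form a connected vertex cover of size at most $k$. Conversely, such a cover extends to one of size exactly $k$. Together with $z$ and all subdividing vertices, it is a valid district.

For item~2, there is a constant $\xi>0$ such that, on graphs of maximum degree three, it is NP-hard to distinguish a minimum vertex cover of size at most $k$ from one of size at least $k+\xi N$~\cite{CC}. Join $z$ to all original vertices, and put $\beta=1/(4c)$. A cover of size $k$ gives a valid district as before.

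Suppose that every cover has size at least $k+\xi N$, and let $T$ be a district containing $z$. Its $j$ original vertices cover at least $e$ edges of $J$, so $j+(m-e)\ge k+\xi N$. Since $c-1\ge\beta$, we get $\sigma(T)\le-\beta\xi N$. A $\delta$-relaxed district has $\sigma(T)\ge-\delta c\,w_1(T)\ge-3\delta cN/2$. These bounds are incompatible for $\delta=\delta_0:=\xi/(7c^2)$.
\end{proof}

\section{Conclusion and Open Problems}

Constant radius is not needed for approximation schemes in relaxed balanced districting, if quasi-polynomial time is allowed. The same holds for finding one cheap district, even in a planar digraph. Our results do not address the conjecture of~\cite{CCD} on exact constraints at constant radius.

\paragraph{Polynomial time.} In both algorithms, the extra time comes from guessing polylogarithmically many vertices for each separator.

\begin{question}
Can Theorem~\ref{thm:pack} or Theorem~\ref{thm:dir} be strengthened to a PTAS?
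\end{question}

\paragraph{Tight compactness.} Our packing algorithm merges districts, which is why Corollary~\ref{cor:compact} loses a factor $O(1/\eps)$ in the radius.

\begin{question}
Is there a scheme for arbitrary $k$ whose districts have radius at most $(1+\eps)k$?
\end{question}

\paragraph{Beyond planar digraphs.} Planarity enters Theorem~\ref{thm:dir} only through Lemma~\ref{lem:spokes}. That lemma fails for a grid with an added universal vertex.

\begin{question}
Does directed Steiner tree have a QPTAS on every minor-free class?
\end{question}

\appendix
\section{Proof of Lemma~\ref{lem:dp}}\label{app}

\paragraph{Dynamic programming states.} Let $\cQ$ be a family of disjoint connected sets, called anchors, and let $X$ be disjoint from them. A component of $G[X\cup\bigcup\cQ]$ is \emph{open} if it contains an anchor, and \emph{closed} otherwise. The \emph{trace} of $X$ consists of the partition of $\cQ$ given by the open components, together with the vector $a(K\cap X)$ for each open component $K$. The \emph{gain} of $X$ is the sum of $f(a(K))$ over the closed components $K$.

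With $m$ anchors there are at most $m^m(nW+1)^{bm}$ traces, where $m\le n$. With no anchors, the gain is $F(X)$.

\paragraph{Transitions.} We use two operations.

\emph{Merge.} Let $X_1$ and $X_2$ be disjoint, with no edge between them. The partition for $X_1\cup X_2$ is the finest common coarsening of their partitions. The vectors add within each class, and the gains add.

\emph{Release.} Move some anchors from $\cQ$ into $X$. The graph $G[X\cup\bigcup\cQ]$ does not change. Add the vector of each released anchor to that of its class. A class left with no anchor becomes closed, and its value under $f$ is added to the gain.

In both operations, the new trace and the increase in gain depend only on the old traces. It therefore suffices to keep one set of maximum gain for each trace.

\paragraph{The family $\cF(V)$.} For a piece $C$ and anchors $\cQ$ outside it, we compute a set of maximum gain in $\cF(C)$ for each trace. Sets of size at most $p$ are enumerated directly. For each cut and each choice of $P$ in~\eqref{eq:family}, add the sets $Y_i$ and the singletons of $P$ to $\cQ$, and solve all children recursively. There are no edges between different children, so we can merge their tables one at a time, starting from the empty set. Then release the anchors just added.

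The top call has $C=V$ and $\cQ=\emptyset$. There are at most $L$ levels, and at most $L(p+h)\le2Lp$ anchors at any time. Each call makes $(nW)^{O(p)}$ recursive calls, and each table has $(nW)^{O(Lp)}$ entries. The total time is $(nW)^{O(Lp)}$.

\paragraph{Bounded treewidth.} Compute a nice tree decomposition of width $O(t)$ with an empty root bag. For each node and each subset $A$ of its bag, use the singletons of $A$ as anchors, and let $X$ range over the sets of vertices forgotten below the node. A join node is a merge. At a forget node, the forgotten vertex is either unused or released. An introduced vertex has no neighbor in $X$, so if it is added to $A$, its effect on the trace is determined by its edges to the other anchors. Each table has $(nW)^{O(t)}$ entries, which gives the stated running time. \qed

\end{document}
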